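# Finite element Green's functions on Lipschitz polytopes: maximum principle, optimal boundary fluxes, and failure under shape regularity alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the finite element Green's function of the Laplacian is pointwise dominated by the continuous one, uniformly up to the boundary. This holds on every Lipschitz polytope, in every dimension and degree, on quasi-uniform and algebraically graded meshes. We deduce the weak discrete maximum principle and maximum-norm stability of the Ritz projection, which were open for nonconvex polyhedra. On quasi-uniform meshes we also obtain $W^{1,\infty}$ stability and boundary flux estimates without logarithms. Finally, we show that shape regularity alone gives neither $L^\infty$ stability up to logarithms nor $W^{1,p}$ stability for any given $p>2$.

## 1. Introduction

### 1.1 Previous results

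Larson and Massing [LM] estimate the error in the boundary flux by controlling discrete harmonic functions in terms of their $L^2$ boundary data. Behind this lies a general question: on which domains and meshes does the finite element Dirichlet problem inherit the potential theory of the continuous one? To our knowledge, the best results are the following, where $k$ is the polynomial degree.

* **Fluxes.** Melenk and Wohlmuth [MW] obtained the $L^2(\partial\Omega)$ rate $h^k$ on convex domains, with an extra logarithm for $k=1$. The rate $h|\log h|$ for Nitsche and multiplier methods is due to [LM]. Horger, Melenk and Wohlmuth [HMW] removed convexity but kept the logarithm. Pfefferer and Vexler [PV] proved a weighted energy bound for $L^2$ data on convex polyhedra.
* **Weak maximum principle and $L^\infty$ stability.** On quasi-uniform meshes these are due to Schatz [S] for polygons and to Leykekhman and Li [LL] for convex polyhedra. Nonconvex polyhedra are listed as open in [Li, LL], and graded meshes in [LL]. Gao and Qiu [GQ] treat nonconvex polyhedra for linear elements on non-obtuse meshes.
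* **Gradient stability.** $W^{1,\infty}$ stability without logarithms is known on convex polygons and polyhedra [RS, GLRS, DRS1], also for mildly graded meshes [DLSW]. See [DRS2] for related estimates on convex polytopes in any dimension. On nonconvex polygons, [S] gives it with a logarithm for $k=1$.
* **General shape-regular meshes.** $W^{1,p}$ stability is known for $p$ close to $2$ [BR]. It is taken as a hypothesis in recent work on adaptivity in $W^{1,p}$ [Ga].

### 1.2 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a connected Lipschitz polytope of diameter $1$, with boundary $\Gamma$. Let $\delta(x)=\operatorname{dist}(x,\Gamma)$. Let $G$ be the Dirichlet Green's function and $\omega^x$ the harmonic measure.

Take a conforming shape-regular mesh of closed simplices $T$, with diameters $h_T$ and barycenters $x_T$, and put $\delta_T=\delta(x_T)$. Except in Theorem 5, assume that for some $C_0$ and $0<\gamma\le1$,

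$$h_S\le C_0\,h_T^{\gamma}\,\big(h_T+\operatorname{dist}(S,T)\big)^{1-\gamma}\qquad\text{for all elements }S,T.\tag{M}$$

The case $\gamma=1$ is quasi-uniformity. Condition (M) also allows the usual gradings $h_T\approx H\,(H^{1/\gamma}+\operatorname{dist}(T,Z))^{1-\gamma}$ towards any set $Z$, such as vertices, edges or $\Gamma$. Every shape-regular mesh satisfies (M) with the excluded value $\gamma=0$.

Let $V_h$ be the Lagrange space of degree $k\ge1$ and $V_h^0=V_h\cap H_0^1(\Omega)$. Let $I_h$ be nodal interpolation and $\Pi_h$ the boundary-preserving Scott–Zhang projection. Unmarked norms are $L^2$ norms. We treat two methods together.

**(S) Strong boundary conditions.** Here $W_h=V_h^0$ and $a_h(v,w)=(\nabla v,\nabla w)$.

**(N) Nitsche's method.** Here $W_h=V_h$ and
$$a_h(v,w)=(\nabla v,\nabla w)-(\partial_nv,w)_\Gamma-(v,\partial_nw)_\Gamma+\beta(h^{-1}\pi v,\pi w)_\Gamma ,$$
where $h$ is the local element diameter. The operator $\pi$ is the identity or the facewise $L^2$ projection onto polynomials of degree $k-1$. The second choice is the stabilized multiplier method of Barbosa, Hughes and Stenberg used in [LM], after elimination of the multiplier. We fix $\beta$ so large that
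$$a_h(v,v)\gtrsim\|v\|_h^2:=\|\nabla v\|^2+\|h^{-1/2}v\|_{L^2(\Gamma)}^2\qquad(v\in W_h).$$

The approximation $u_h$ of $u$ is defined by $u_h-\Pi_hu\in W_h$ and $a_h(u-u_h,\chi)=0$ for all $\chi\in W_h$. We require $u\in W^{1,1}$ for (S) and $u\in W^{2,1}$ for (N). For (S) and $u\in H_0^1$, $u_h$ is the Ritz projection $R_hu$. The discrete flux is
$$\Sigma_h=\partial_nu_h\ \text{ for (S)},\qquad \Sigma_h=\partial_nu_h-\beta h^{-1}\pi(u_h-u)\ \text{ for (N)}.$$

Outside Section 6, constants in $\lesssim$ and $\approx$ depend only on $d,k,\beta,C_0,\gamma$, the shape regularity, and the Lipschitz character of $\Omega$.

### 1.3 New results

The discrete Green's function $G_h(x,\cdot)\in W_h$ is defined by $a_h(G_h(x,\cdot),\chi)=\chi(x)$ for $\chi\in W_h$. Put
$$\Lambda(x,r)=r^{2-d}\quad(d\ge3),\qquad \Lambda(x,r)=\log(2+\delta(x)/r)\quad(d=2).$$
Let $G_{TS}=G(x_T,x_S)$ for $S\ne T$, and $G_{TT}=\Lambda(x_T,h_T)$.

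**Theorem 1 (domination).** *For all $x\in T$ and $y\in S$, $\ |G_h(x,y)|\lesssim G_{TS}$.*

Thus $G_h$ inherits the full decay of $G$ at every face, edge and vertex, although it need not be positive.

Let $H_hg\in V_h$ be the discrete harmonic extension of $g$. For (S), $g\in V_h|_\Gamma$. For (N), $g\in L^1(\Gamma)$ and $a_h(H_hg,\chi)=(g,\beta h^{-1}\pi\chi-\partial_n\chi)_\Gamma$. Let $\bar g$ be the mean of $|g|$ on each boundary face of the mesh, and let $Nv(\xi)=\sup\{|v(x)|:|x-\xi|<2\delta(x)\}$.

**Theorem 2 (maximum principle).** *For every element $T$,*
$$\|H_hg\|_{L^\infty(T)}\lesssim\int_\Gamma\bar g\,d\omega^{x_T}.$$
*Hence $\|H_hg\|_{L^\infty(\Omega)}\lesssim\|g\|_{L^\infty(\Gamma)}$, and $\|N(H_hg)\|_{L^p(\Gamma)}\lesssim\|g\|_{L^p(\Gamma)}$ for $2\le p\le\infty$.*

**Theorem 3 (pointwise best approximation).**

*(a) Let $\ell_h=\log(2/h_{\min})$ if $k=1$ and $\ell_h=1$ if $k\ge2$. For $u\in H_0^1\cap L^\infty$,*
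$$\|u-R_hu\|_{L^\infty}\lesssim\ell_h\inf_{v\in V_h^0}\|u-v\|_{L^\infty}.$$

*(b) On quasi-uniform meshes, for both methods and $u\in W^{1,\infty}$,*
$$\|\nabla(u-u_h)\|_{L^\infty}\lesssim\inf_{v\in V_h}\|\nabla(u-v)\|_{L^\infty}.$$

The logarithm in (a) cannot be removed in general [Ha].

**Theorem 4 (fluxes).** *Let the mesh be quasi-uniform of size $h$. Let $1\le m\le k$, $1\le q<\infty$ and $u\in W^{m+1,q}(\Omega)$. For both methods,*
$$\|\partial_nu-\Sigma_h\|_{L^q(\Gamma)}\lesssim h^m\Big(\int_\Omega\frac{h^k\,|D^{m+1}u|^q}{(h+\delta)^{k+1}}\Big)^{1/q}\lesssim h^m\sup_{t>0}t^{-1/q}\|D^{m+1}u\|_{L^q(\{\delta<t\})}.$$

For $q=2$, the supremum is finite if $u\in B^{m+3/2}_{2,1}(\Omega)$; see [HMW, §2.1]. For $m=1$ it is also finite under the hypothesis of [LM]. So the logarithm in the earlier flux estimates is unnecessary for these methods.

**Theorem 5 (shape regularity is not enough).** *Let $d=2$, $k=1$, and use (S). In each case below there is a sequence of conforming meshes with $h_{\max}\to0$ and only finitely many triangle shapes.*

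*(a) Given $p>2$, on the unit square the approximations of the harmonic polynomial $u=x_1x_2$ satisfy $\|\nabla u_h\|_{L^p}\to\infty$.*

*(b) On any non-square rhombus, $\|R_h\|_{L^\infty\to L^\infty}\ge c\,h_{\min}^{-\alpha}$ for some $c,\alpha>0$.*

Thus Theorem 3(a) holds for every $\gamma>0$ and fails for $\gamma=0$. The meshes in Theorem 5 are specially constructed, and we make no claim about meshes produced by bisection.

The main tool, Lemma 3.2, transfers decay estimates from harmonic to discrete harmonic functions without loss. Comparison with harmonic functions at every scale goes back to Campanato. It was used in homogenization by Avellaneda and Lin [AL], and for finite elements by Dolzmann [Do] and in [DRS2]; see also [SZ] for large-scale harmonic measure. Our new step is to apply it to the boundary Harnack principle, so that no knowledge of corner singularities is needed.

## 2. Preliminaries

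**The mesh.** Put $r_{ST}=|x_S-x_T|$ for $S\ne T$, and $r_{TT}=h_T$. Each $T$ contains a ball of radius $\approx h_T$ about $x_T$. Hence $\delta_T\gtrsim h_T$ and $r_{ST}\gtrsim h_S+h_T$. By (M),
$$h_S\lesssim r\,(h_T/r)^\gamma\qquad\text{if }r\gtrsim h_T\text{ and }\operatorname{dist}(x_T,S)\le r.\tag{2.1}$$
In particular, $r_{ST}\lesssim h_S$ implies $r_{ST}\approx h_S\approx h_T$.

We freely use local inverse, trace and Scott–Zhang estimates. For $v\in V_h$, let $v^0\in V_h^0$ be obtained by setting the boundary nodal values to zero. By scaling,
$$\|\nabla v^0\|+\|h^{-1}(v-v^0)\|\lesssim\|v\|_h.\tag{2.2}$$

**Potential theory.** For $z\in\Omega$ put
$$\|v\|_{z,r}=r^{-d/2}\|v\|_{L^2(\Omega\cap B(z,r))},\qquad \|v\|_{T,r}=\|v\|_{x_T,r}.$$
Let $\mathcal H(z,r)$ be the space of square-integrable harmonic functions on $\Omega\cap B(z,r)$ that vanish continuously on $\Gamma\cap B(z,r)$.

We use Hardy's inequality $\|v/\delta\|\lesssim\|\nabla v\|$ on $H_0^1$, and the following classical facts for Lipschitz domains [Da, JK, Ke]. Radii are at most $1$.

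**(P1)** $G(x,y)\lesssim\Lambda(x,|x-y|)$. The reverse inequality holds if $\delta(x),\delta(y)\gtrsim|x-y|$.

**(P2)** Each $B(z,s)$ contains points $y\in\Omega$ with $\delta(y)\gtrsim s$. There is $\theta\in(0,1/8]$ such that, if $U\in\mathcal H(z,s/\theta)$ is positive, then $\|U\|_{z,s}\approx U(y)$ for all such $y$, and
$$\frac{\|w\|_{z,s'}}{\|U\|_{z,s'}}\lesssim\frac{\|w\|_{z,s}}{\|U\|_{z,s}}\qquad(w\in\mathcal H(z,s),\ s'\le s).$$

The first estimate is Carleson's estimate together with Harnack's inequality. The second is the boundary or interior Harnack principle. For signed $w$, apply that principle to the harmonic function on $\Omega\cap B(z,s/2)$ with boundary values $|w|$. This function majorizes $|w|$, and it is $\lesssim\|w\|_{z,s}$ because the zero extension of $|w|$ is subharmonic.

**(P3)** Suppose $F\subset\Gamma$ contains a surface ball of radius $\gtrsim\delta(y)$ at distance $\lesssim\delta(y)$ from $y$. Then $\omega^y(F)\gtrsim1$, and $\delta(y)^{d-2}G(x,y)\lesssim\omega^x(F)$ whenever $|x-y|\gtrsim\delta(y)$.

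**(P4)** For some $\alpha>0$, $|w(z)|\lesssim(\delta(z)/r)^\alpha\sup|w|$ for all $w\in\mathcal H(z,r)$.

## 3. A transfer principle

Call $v\in V_h$ *$h$-harmonic* in an open ball $B$ if $a_h(v,\chi)=0$ for all $\chi\in W_h$ supported in $B$. For (S), we also require $v=0$ on $\Gamma\cap B$.

**Lemma 3.1.** *There is $\sigma>0$ with the following property. If $8r\ge h_T$ and $v$ is $h$-harmonic in $B(x_T,8r)$, then some $w\in\mathcal H(x_T,r)$ satisfies*
$$\|v-w\|_{T,r}\lesssim(h_T/r)^\sigma\|v\|_{T,8r}.$$

*Proof.* Rescale so that $r=1$, normalize $\|v\|_{T,8}=1$, and write $B_s=B(x_T,s)$. Let $\varepsilon$ be the largest diameter of an element meeting $B_8$. By (2.1), $\varepsilon\lesssim h_T^\gamma$. We may assume $\varepsilon\le1/100$, since otherwise $w=0$ works.

*Step 1: local energy.* Let $\eta$ be a cutoff equal to $1$ on $B_3$ and supported in $B_4$. Let $a_{ij}$ be the matrix of $a_h$ in the nodal basis, and let $\eta_i,v_i$ be nodal values. By symmetry,
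$$a_h(I_h(\eta v),I_h(\eta v))-a_h(v,I_h(\eta^2v))=-\tfrac12\sum_{i,j}a_{ij}(\eta_i-\eta_j)^2v_iv_j.$$
The second term on the left vanishes. If $a_{ij}\ne0$, the two nodes lie in one element $S$, with $|a_{ij}|\lesssim h_S^{d-2}$ and $|\eta_i-\eta_j|\lesssim h_S$. Hence $\|I_h(\eta v)\|_h\lesssim1$.

Put $v_0=(I_h(\eta v))^0$ and $D=\Omega\cap B_1$. By (2.2),
$$\|\nabla v_0\|\lesssim1,\qquad\|v-v_0\|_{L^2(D)}\lesssim\varepsilon.$$

*Step 2: a dual problem.* Let $w$ be harmonic in $D$ with $e=v_0-w\in H_0^1(D)$. Then $w\in\mathcal H(x_T,1)$. Let $\phi\in H_0^1(D)$ solve $-\Delta\phi=e$, so that $\|e\|^2=(\nabla v_0,\nabla\phi)$.

Put $\varrho=\operatorname{dist}(\cdot,\partial D)$. The Hardy inequalities of $\Omega$ and $B_1$ give $\|\psi/\varrho\|\le C_H\|\nabla\psi\|$ on $H_0^1(D)$, with $C_H\ge1$. Take $\tau=1/(2C_H)$ and $\mu=(\varrho+\varepsilon)^{-\tau}$. Then
$$\|\nabla(\mu\phi)\|^2=(e,\mu^2\phi)+\|\phi\nabla\mu\|^2\le C_H\|\varrho\mu e\|\,\|\nabla(\mu\phi)\|+\tfrac14\|\nabla(\mu\phi)\|^2.$$
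Since $\varrho\mu\le1$, we get $\|\mu\nabla\phi\|+\|\mu\phi/\varrho\|\lesssim\|e\|$. On the layer $A=\{\varrho<8\varepsilon\}$ this gives
$$\|\nabla\phi\|_{L^2(A)}+\varepsilon^{-1}\|\phi\|_{L^2(A)}\lesssim\varepsilon^\tau\|e\|.$$

*Step 3: a discrete test function.* Choose $\zeta\in C_c^\infty(D)$ with $\zeta=0$ where $\varrho\le4\varepsilon$, $\zeta=1$ outside $A$, and $|D^j\zeta|\lesssim\varepsilon^{-j}$ for $j\le2$. Then
$$\|\nabla(\phi-\zeta\phi)\|\lesssim\varepsilon^\tau\|e\|,\qquad\|D^2(\zeta\phi)\|=\|\Delta(\zeta\phi)\|\lesssim\varepsilon^{\tau-1}\|e\|.$$
So $\chi=\Pi_h(\zeta\phi)$ satisfies $\|\nabla(\phi-\chi)\|\lesssim\varepsilon^\tau\|e\|$.

The support of $\chi$ consists of elements inside $D$. These do not touch $\Gamma$, and $v_0=v$ on them. Thus $(\nabla v_0,\nabla\chi)=a_h(v,\chi)=0$, and
$$\|e\|^2=(\nabla v_0,\nabla(\phi-\chi))\lesssim\varepsilon^\tau\|e\|.$$
Take $\sigma=\gamma\tau$. ∎

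**Lemma 3.2 (transfer).** *Let $h_T\le R\le1$. Let $P$ be a subspace of $V_h$ whose elements belong to $\mathcal H(x_T,R)$ and are $h$-harmonic in $B(x_T,R)$. Put $E(v,s)=\min_{p\in P}\|v-p\|_{T,s}$. Let $m>0$ be a function on $(0,R]$ with $m(s')\approx m(s)$ for $s/8\le s'\le s$. Suppose that*
$$\frac{E(w,s')}{m(s')}\lesssim\frac{E(w,s)}{m(s)}\qquad\text{for all }s'\le s\le R,\ w\in\mathcal H(x_T,s).\tag{3.1}$$
*Then every $v$ that is $h$-harmonic in $B(x_T,R)$ satisfies*
$$\frac{E(v,s)}{m(s)}\lesssim\frac{E(v,R)}{m(R)}\qquad(h_T\le s\le R).$$

*Proof.* Put $r_j=8^{-j}R$, $\varepsilon_j=(h_T/r_j)^\sigma$ and $F_j=E(v,r_j)/m(r_j)$. If $r_j\ge h_T$, apply Lemma 3.1 to $v-p$ with the best $p\in P$. This gives $w_j\in\mathcal H(x_T,r_{j+1})$ with
$$\|v-w_j\|_{T,r_{j+1}}\lesssim\varepsilon_jF_j\,m(r_j).$$
For $r_n\ge h_T$, write
$$v=w_0+\sum_{j=1}^n(w_j-w_{j-1})+(v-w_n)\qquad\text{on }\Omega\cap B(x_T,r_{n+1}).$$
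Apply (3.1), with $s'=r_{n+1}$, to $w_0$ with $s=r_1$ and to $w_j-w_{j-1}$ with $s=r_{j+1}$. Since $E(\cdot,s')$ is a seminorm,
$$F_{n+1}\le CF_0+C\sum_{j=0}^n\varepsilon_jF_j.$$
Now $\sum_{j\le n}\varepsilon_j\lesssim1$, so the discrete Gronwall inequality gives $F_{n+1}\lesssim F_0$. Intermediate radii follow from the doubling property of $m$. ∎

Let $P_j$ be the space of harmonic polynomials of degree less than $j$, with $P_0=\{0\}$.

**Corollary 3.3.** *Let $v$ be $h$-harmonic in $B(x_T,R)$, where $R\ge h_T$.*

*(a) If $R\le\theta$ and $U\in\mathcal H(x_T,R/\theta)$ is positive, then*
$$\|v\|_{L^\infty(T)}\lesssim U(x_T)\,\|v\|_{T,R}\big/\|U\|_{T,R}.$$

*(b) If $B(x_T,R)\subset\Omega$, $0\le j\le k+1$ and $h_T\le s\le R$, then*
$$\min_{p\in P_j}\|v-p\|_{T,s}\lesssim(s/R)^j\min_{p\in P_j}\|v-p\|_{T,R}.$$

*Proof.* For (a), take $P=\{0\}$ and $m(s)=\|U\|_{T,s}$. By (P2), the hypotheses of Lemma 3.2 hold and $m(h_T)\approx U(x_T)$. Finish with an inverse estimate. For (b), take $P=P_j$ and $m(s)=s^j$. Then (3.1) follows from interior derivative estimates and Taylor's theorem. ∎

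## 4. Proofs of Theorems 1 and 2

We first note that
$$\|v\|_{T,s}^2\lesssim\Lambda(x_T,s)\,\|v\|_h^2\qquad(v\in W_h,\ h_T\le s\le1).\tag{4.1}$$
Indeed, let $D=\Omega\cap B(x_T,s)$. The best constant in $\|v\|_{L^2(D)}^2\le C\|\nabla v\|^2$ on $H_0^1(\Omega)$ is the norm of the operator with kernel $G$ on $L^2(D)$. By Schur's test and (P1), this norm is $\lesssim s^d\Lambda(x_T,s)$. This bounds $v^0$, while (2.1) and (2.2) give $\|v-v^0\|_{L^2(D)}\lesssim s\|v\|_h$.

**Proof of Theorem 1.** Put $r=r_{ST}$, $s=\theta r/2$ and $\Lambda=\Lambda(x_T,r)\approx\Lambda(x_S,r)$.

Suppose first that $s<\max(h_S,h_T)$. Then $r\approx h_S\approx h_T$, and $G_{TS}\approx\Lambda$ by (P1). By (4.1) and an inverse estimate, evaluation at $x$ or at $y$ has norm $\lesssim\Lambda^{1/2}$ on $(W_h,\|\cdot\|_h)$. Coercivity gives $|G_h(x,y)|\lesssim\Lambda$.

Now let $s\ge\max(h_S,h_T)$. Let $f$ be supported in $\Omega\cap B(x_S,s)$ with $\|f\|_{S,s}=1$. Let $v\in W_h$ solve $a_h(v,\chi)=s^{-d}(f,\chi)$. Using (4.1) twice, we get $\|v\|_h\lesssim\Lambda^{1/2}$ and $\|v\|_{T,s}\lesssim\Lambda$. Moreover, $v$ is $h$-harmonic in $B(x_T,s)$.

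Choose $y_0\in\Omega\cap B(x_S,s)$ with $\delta(y_0)\gtrsim s$. The function $U=G(\cdot,y_0)$ lies in $\mathcal H(x_T,r/2)$, and $\|U\|_{T,s}\approx\Lambda$ by (P1) and (P2). Corollary 3.3(a) gives
$$s^{-d}\,|(f,G_h(x,\cdot))|=|v(x)|\lesssim G(x_T,y_0).$$
Take the supremum over $f$ and use (P2):
$$\|G_h(x,\cdot)\|_{S,s}\lesssim G(x_T,y_0)\approx\|G(x_T,\cdot)\|_{S,s}.$$
Finally, $G_h(x,\cdot)$ is $h$-harmonic in $B(x_S,s)$. Corollary 3.3(a), applied at $S$ with $U=G(x_T,\cdot)$, gives $|G_h(x,y)|\lesssim G(x_T,x_S)$. ∎

**Proof of Theorem 2.** If $S$ touches a boundary face $F$ of the mesh, then $\delta_S\approx h_S$. So (P3) gives, for all $T$ including $T=S$,
$$h_S^{d-2}G_{TS}\lesssim\omega^{x_T}(F).\tag{4.2}$$
For (N), we have $H_hg(x)=(g,\beta h^{-1}\pi G_h(x,\cdot)-\partial_nG_h(x,\cdot))_\Gamma$. For (S), let $\tilde g\in V_h$ extend $g$ by zero interior nodal values. Then $H_hg(x)=\tilde g(x)-(\nabla\tilde g,\nabla G_h(x,\cdot))$.

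In both cases, Theorem 1 and inverse estimates give, for $x\in T$,
$$|H_hg(x)|\lesssim\sum_F\bar g|_F\sum_{S\cap F\ne\emptyset}h_S^{d-2}G_{TS}\lesssim\sum_F\bar g|_F\;\omega^{x_T}(F).$$
The term $\tilde g(x)$ is covered by $S=T$. This proves the first estimate, and the maximum principle follows from $\omega^{x_T}(\Gamma)=1$.

If $x\in T$ and $|x-\xi|<2\delta(x)$, then $|x_T-\xi|\lesssim\delta_T$. Hence $N(H_hg)$ is bounded by a constant times a nontangential maximal function, of larger aperture, of the harmonic extension of $\bar g$. By Dahlberg's theorem [Da, Ke], that function has $L^p(\Gamma)$ norm $\lesssim\|\bar g\|_{L^p}\le\|g\|_{L^p}$ for $2\le p\le\infty$. ∎

## 5. Proofs of Theorems 3 and 4

For a pair of elements $T,S$, put $\rho_S=\min(\delta_S,r_{ST})\gtrsim h_S$ and $\rho_T=\min(\delta_T,r_{ST})\gtrsim h_T$. Define
$$K_{TS}=(h_S/\rho_S)^{k+1}\,h_S^{d-2}\,\min\big(G_{TS},\,r_{ST}^{2-d}\big).$$
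Let $S^+$ be the union of $S$ and the elements sharing a face with it.

### 5.1 A localized error estimate

**Lemma 5.1.** *For $x\in T$ there is $p\in P_{k+1}$, with $p=0$ if $S$ touches $\Gamma$, such that*
$$h_S^{d-2}\,\|G_h(x,\cdot)-p\|_{L^\infty(S^+)}\lesssim K_{TS}.$$

*Proof.* Put $\phi=G_h(x,\cdot)$ and $r=r_{ST}$. Fix a large constant $L$, and then a much larger constant $L'$.

If $\rho_S<Lh_S$, take $p=0$. This covers the case where $S$ touches $\Gamma$. For elements $S'\subset S^+$ we have $G_{TS'}\approx G_{TS}$. This follows from Harnack's inequality inside $S\cup S'$, or from (P1) if $T\in\{S,S'\}$. So $|\phi|\lesssim G_{TS}$ on $S^+$.

If $\rho_S\ge Lh_S$, put $s=\rho_S/4$. By (2.1), $S^+\subset B(x_S,s)$, and all elements meeting this ball have diameter at most $s$. In particular $T$ does not meet it, so $\phi$ is $h$-harmonic there. By Theorem 1 and Harnack's inequality, $|\phi|\lesssim G_{TS}$ on the ball. Corollary 3.3(b) with $j=k+1$ and an inverse estimate give $p$ with
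$$\|\phi-p\|_{L^\infty(S^+)}\lesssim(h_S/\rho_S)^{k+1}\min_{c\in\mathbb R}\|\phi-c\|_{S,s}.\tag{5.1}$$

By (P1), $G_{TS}\lesssim r^{2-d}$ unless $d=2$ and $\delta_S\ge L'r$. So only this case remains. In it, $\rho_S=r$, $G_{TS}\gtrsim1$, and $S$ does not touch $\Gamma$. If $r<Lh_S$, choose $s\ge h_S$ with $s\approx h_S$ and $S^+\subset B(x_S,s)$. Then (5.1) holds with a constant $p$. Whether or not $r<Lh_S$, we have $s\approx r$, and it suffices to prove $\min_c\|\phi-c\|_{S,s}\lesssim1$.

Let $f$ be supported in $B(x_S,s)$, with mean zero and $\|f\|_{S,s}=1$. Let $v\in W_h$ solve $a_h(v,\chi)=s^{-2}(f,\chi)$. We must show $|v(x)|\lesssim1$. Poincaré's inequality gives $\|v\|_h\lesssim1$.

Let $\mu_j(\chi)$ be the mean of $\chi$ over $\{2^js<|y-x_S|<2^{j+1}s\}$, for $0\le j\le J$, where $J$ is maximal with $2^{J+1}s\le\delta_S$. For $j<J$, let $\phi_j\in W_h$ solve $a_h(\phi_j,\cdot)=\mu_j-\mu_{j+1}$. Then $\|\phi_j\|_h\lesssim1$ by Poincaré's inequality, and $\phi_j$ is $h$-harmonic in $B(x_S,2^js)$. Corollary 3.3(b), with constants as the polynomial space, gives
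$$|\mu_j(v)-\mu_{j+1}(v)|=s^{-2}|(f,\phi_j)|\le\min_c\|\phi_j-c\|_{S,s}\lesssim2^{-j}.$$
Also $|\mu_J(v)|\lesssim\|v\|_{S,\delta_S}\lesssim1$ by (4.1). Hence $|\mu_0(v)|\lesssim1$, and Poincaré's inequality gives $\|v\|_{T,r/4}\lesssim1$.

If $r<Lh_S$, then $h_T\approx r$, and an inverse estimate gives $|v(x)|\lesssim1$. Otherwise $h_T\le r/4$ and $v$ is $h$-harmonic in $B(x_T,r/4)$. Then Corollary 3.3(b) with $P_0$ gives the same bound. ∎

**Proposition 5.2.** *Let $v\in V_h$ with $u_h-v\in W_h$. Put $e=u-v$ and*
$$E_S=h_S^{-d}\|e\|_{L^1(S)}+h_S^{1-d}\|e\|_{L^1(\partial S)}+h_S^{2-d}\|\partial_ne\|_{L^1(\partial S\cap\Gamma)},$$
*omitting the last term for (S). Then*
$$\|u_h-v\|_{L^\infty(T)}\lesssim\sum_SK_{TS}E_S,\qquad\|\nabla(u_h-v)\|_{L^\infty(T)}\lesssim\sum_S\rho_T^{-1}K_{TS}E_S.$$

*Proof.* Elementwise integration by parts gives $a_h(e,\chi)=\sum_S\lambda_S(\chi)$ for $\chi\in V_h$, where
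$$\lambda_S(\chi)=-\int_Se\,\Delta\chi+\frac12\int_{\partial S\setminus\Gamma}e\,[\partial_n\chi]+\int_{\partial S\cap\Gamma}b.$$
Here $[\partial_n\chi]$ is the sum of the two outward normal derivatives. The boundary integrand is $b=e\,\partial_n\chi$ for (S), and $b=\beta h^{-1}e\,\pi\chi-\chi\,\partial_ne$ for (N).

Inverse estimates give $|\lambda_S(\chi)|\lesssim h_S^{d-2}E_S\|\chi\|_{L^\infty(S^+)}$. If $S$ does not touch $\Gamma$, then $\lambda_S$ vanishes on $P_{k+1}$.

Let $z_S\in W_h$ solve $a_h(z_S,\cdot)=\lambda_S$ on $W_h$. Then $u_h-v=\sum_Sz_S$. By Lemma 5.1,
$$|z_S(x)|=|\lambda_S(G_h(x,\cdot))|\lesssim K_{TS}E_S\qquad(x\in T).$$
This proves the first bound.

It remains to show $|\nabla z_S|\lesssim\rho_T^{-1}K_{TS}E_S$ on $T$. If $\rho_T<Lh_T$, use an inverse estimate. Otherwise, by (2.1), $B(x_T,\rho_T/4)$ does not meet $S^+$, so $z_S$ is $h$-harmonic there. By (2.1) and Harnack's inequality, $K_{T'S}\approx K_{TS}$ for all $T'$ meeting this ball. Now use Corollary 3.3(b) with $j=1$ and $s=h_T$, followed by an inverse estimate. ∎

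### 5.2 Proof of Theorem 3(a)

Since $E_S\lesssim\|u-v\|_{L^\infty}$, it suffices to show $\sum_SK_{TS}\lesssim\ell_h$.

Group the elements by the dyadic size $t$ of $r_{ST}$, where $h_T\lesssim t\le1$. Each group has volume $\lesssim t^d$, so (2.1) gives
$$Y(T):=\sum_S\frac{|S|}{r_{ST}^{\,d}}\Big(\frac{h_S}{r_{ST}}\Big)^{k-1}\lesssim\sum_t(h_T/t)^{\gamma(k-1)}\lesssim\ell_h.$$
The terms $K_{TS}$ with $S=T$ or $r_{ST}\le\delta_S$ have sum $\lesssim Y(T)$. For the other terms, (P3) gives
$$K_{TS}\lesssim|S|\,\delta_S^{-d}(h_S/\delta_S)^{k-1}\,\omega^{x_T}\big(\Gamma\cap B(x_S,2\delta_S)\big).$$
Their sum is therefore bounded by a constant times
$$\int_\Gamma\ \sum_{S:\,|x_S-\xi|<2\delta_S}\frac{|S|}{\delta_S^{\,d}}\Big(\frac{h_S}{\delta_S}\Big)^{k-1}d\omega^{x_T}(\xi).$$
Fix $\xi$ and an element $T'\ni\xi$. For each $S$ in the inner sum, (2.1) gives $h_{T'}\lesssim\delta_S$, and hence $r_{ST'}\lesssim\delta_S$. So the inner sum is $\lesssim Y(T')\lesssim\ell_h$. ∎

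### 5.3 Proof of Theorem 3(b)

On a quasi-uniform mesh we claim that
$$\sum_S(h/\rho_T)\,K_{TS}\lesssim1.\tag{5.2}$$

If $S=T$ or $r_{ST}\le\delta_T/2$, then $\rho_S\approx\rho_T\approx r_{ST}$. These terms contribute $\lesssim\sum_S|S|\,h\,r_{ST}^{-d-1}\lesssim1$.

For the other terms, $\delta_S<3r_{ST}$, $\rho_S\approx\delta_S$ and $\rho_T\approx\delta_T$. They contribute $\lesssim(h/\delta_T)\sum_tU_t(x_T)$, where $t\gtrsim h$ is dyadic and
$$U_t(x)=\sum_{S:\ t\le\delta_S<2t,\ |x-x_S|>t/3}|S|\,t^{-2}\,G(x,x_S).$$
By (P3), for all $x\in\Omega$,
$$U_t(x)\lesssim\sum_{t\le\delta_S<2t}|S|\,t^{-d}\,\omega^x\big(\Gamma\cap B(x_S,4t)\big)\lesssim1.$$
On $\{\delta<t/2\}$ the restriction $|x-x_S|>t/3$ holds automatically. So $U_t$ is harmonic there and vanishes on $\Gamma$. By (P4), $U_t(x_T)\lesssim\min(1,(\delta_T/t)^\alpha)$. The contribution is thus $\lesssim(h/\delta_T)\log(2+\delta_T/h)\lesssim1$, which proves (5.2).

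With $v=\Pi_hu$ we have $E_S\lesssim h\|\nabla u\|_{L^\infty}$. Proposition 5.2 and (5.2) give $\|\nabla u_h\|_{L^\infty}\lesssim\|\nabla u\|_{L^\infty}$. Since $u\mapsto u_h$ is a linear projection onto $V_h$, best approximation follows. ∎

### 5.4 Proof of Theorem 4

Let $\mathcal B$ be the set of elements touching $\Gamma$. For $T\in\mathcal B$ we have $\rho_T\approx h$ and $\rho_S\approx\delta_S$. By (5.2), $\sum_SK_{TS}\lesssim1$. By (4.2) with $S$ and $T$ exchanged,
$$\sum_{T\in\mathcal B}K_{TS}\lesssim(h/\delta_S)^{k+1}\sum_F\omega^{x_S}(F)=(h/\delta_S)^{k+1}.$$
Take $v=\Pi_hu$. Proposition 5.2 and Hölder's inequality give
$$\sum_{T\in\mathcal B}\|u_h-v\|_{L^\infty(T)}^q\le C^q\sum_S(h/\delta_S)^{k+1}E_S^q.$$
We have $E_S\lesssim h^{m+1-d/q}\|D^{m+1}u\|_{L^q(\tilde S)}$, where $\tilde S$ is the union of the elements touching $S$. Also $h+\delta\approx\delta_S$ on $\tilde S$. Inverse estimates now give
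$$\|\nabla(u_h-v)\|_{L^q(\Gamma)}+h^{-1}\|u_h-v\|_{L^q(\Gamma)}\lesssim h^m\Big(\int_\Omega\frac{h^k\,|D^{m+1}u|^q}{(h+\delta)^{k+1}}\Big)^{1/q}.$$
Local interpolation and trace estimates give the same bound for $u-v$. This proves the first inequality of the theorem.

For the second, the weight is $\lesssim2^{-jk}(2^jh)^{-1}$ where $h+\delta\approx2^jh$. The sum over $j\ge0$ converges because $k\ge1$. ∎

## 6. Proof of Theorem 5

If the four sides of a rhombus are mesh edges, its boundary data have one degree of freedom modulo affine functions. We build self-similar meshes that amplify this degree of freedom.

### 6.1 Self-similar meshes

Let $Q$ be a rhombus with unit sides and corners $q_1,\dots,q_4$ in cyclic order. Let $\vartheta$ be its angle at $q_1$. For a similar copy $P$, with side $s_P$ and corresponding corners $p_i$, define the *twist*
$$t(v,P)=v(p_1)-v(p_2)+v(p_3)-v(p_4).$$
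It vanishes on affine functions, and it is additive when $P$ is cut into $M^2$ equal parallel copies. If $e_1,e_2$ are the unit edge vectors at $p_1$, then
$$t(v,P)=\frac1{\sin\vartheta}\int_Pe_1\cdot D^2v\,e_2\qquad(v\in H^2(P)).\tag{6.1}$$
Let $g$ be affine on each side of $Q$, equal to $1$ at $q_3$ and to $0$ at the other corners.

A *pattern* is an edge-to-edge partition of $Q$ into triangles and similar copies of $Q$, called *children*. We require that the children lie in the interior of $Q$, and that the only vertices on $\partial Q$ are its corners.

Given a pattern, let $\mathcal T_0$ cut $Q$ into two triangles. Let $\mathcal T_{n+1}$ be the pattern with each child replaced by a copy of $\mathcal T_n$. These meshes are conforming and use finitely many triangle shapes. Call the $n$-th generation rhombi the *leaves* of $\mathcal T_n$.

Let $u_n$ be the discrete harmonic function on $\mathcal T_n$ with boundary values $g$. Affine functions are discrete harmonic, so on a child $c=\Phi_c(Q)$, where $\Phi_c$ is the similarity,
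$$u_{n+1}=\text{affine}+t(u_{n+1},c)\,u_n\circ\Phi_c^{-1}.\tag{6.2}$$
Hence twists multiply from one generation to the next.

**Lemma 6.1.** *Let $K$ be empty, or a closed triangle spanned by a side of $Q$ and an interior point. Let $u$ minimize $\|\nabla u\|$ among functions in $H^1(Q)$ that have trace $g$ and are affine on $K$. Thus $u$ is harmonic in $O=\operatorname{int}Q\setminus K$.*

*Let $P_1,\dots,P_l$ be similar copies of $Q$ whose $\kappa s_{P_j}$-neighborhoods are disjoint and lie in $O$. Suppose $Z^2:=\sum_js_{P_j}^4\|D^2u\|_{L^\infty(P_j)}^2>0$.*

*For each $\varepsilon>0$ there is a pattern, whose children are obtained by cutting each $P_j$ into $M^2$ equal copies, such that*
$$|t(u_n,P_j)-t(u,P_j)|\le\varepsilon Z\qquad\text{for all }j\text{ and all }n\ge1.$$
*The integer $M$ depends only on $\varepsilon,\kappa,Q$ and an upper bound for $\|\nabla u\|$.*

*Proof.* Constants here depend only on $\kappa$, $Q$ and the bound for $\|\nabla u\|$. Interior estimates give $Z\lesssim\|\nabla u\|$.

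On $P_j$, let $w$ be the piecewise linear interpolant of $u$, with each child carrying a copy of $\mathcal T_0$. Extend $w-u$ to the neighborhood of $P_j$ and cut it off. This gives $w\in H^1(Q)$, equal to $u$ on $K\cup\partial Q$, with
$$\|\nabla(u-w)\|\lesssim Z/M.\tag{6.3}$$

Next we make $w$ piecewise linear in $O'=O\setminus\bigcup_jP_j$. Mark on $\partial O'$ the corners of $Q$, of $K$ and of the children. The trace of $w$ is affine between marked points. Recall that a planar straight-line graph can be completed to a triangulation without adding vertices. So there is a piecewise linear $w'$ on $O'$ with the same trace and only marked vertices.

Approximate $w-w'\in H_0^1(O')$ to within $Z/M$ by a compactly supported piecewise linear function. Overlay its edges with those of $w'$ and complete to a triangulation. This creates no new vertex on $\partial O'$. Together with $K$ and the children, we obtain a pattern, and a modified $w$ that is piecewise linear on $\mathcal T_1$ and still satisfies (6.3).

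On each child, $w=\text{affine}+t(u,c)\,u_0\circ\Phi_c^{-1}$. By (6.1), $\sum_ct(u,c)^2\lesssim Z^2/M^2$. Replacing $u_0$ by $u_n$ in each child gives a finite element function on $\mathcal T_{n+1}$ with trace $g$.

All such finite element functions are affine on $K$, so $u_{n+1}$ is the best approximation to $u$ among them. Since the Dirichlet energy is invariant under similarities,
$$\|\nabla(u-u_{n+1})\|\le C\,(Z/M)\,(1+\|\nabla u_n\|).$$
Take $M$ so large that $CZ/M\le1/2$. By induction $\|\nabla u_n\|\lesssim1$. Hence $\|\nabla(u_n-w)\|\lesssim Z/M$ for all $n\ge1$.

The function $u_n-w$ is affine on each side of a child $c$. By the trace inequality, its increment along that side is $\lesssim\|\nabla(u_n-w)\|_{L^2(c)}$. Its twist on $P_j$ is a sum of $2M$ such increments, so it is $\lesssim M^{1/2}Z/M$ by Cauchy–Schwarz. Since $t(w,P_j)=t(u,P_j)$, the lemma follows for large $M$. ∎

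In both parts of Theorem 5, the final mesh $\mathcal T_n^*$ is obtained by cutting $Q$ into $n^2$ equal cells and placing a translate of $\frac1n\mathcal T_n$ in each. Then $h_{\max}\to0$, and $h_{\min}\ge c_0^n$ for some $c_0\in(0,1)$.

### 6.2 Proof of part (b)

Let $\vartheta\ne\pi/2$ and $K=\emptyset$. The function $g$ is the trace of a quadratic polynomial and $Q$ is convex, so $u\in H^2(Q)$.

Write the holomorphic function $\partial_{11}u-i\,\partial_{12}u$ as $|D^2u|e^{-i\varphi}$, where $|D^2u|$ is the operator norm. For unit vectors $e_1,e_2$ with polar angles $\varphi_1,\varphi_2$,
$$e_1\cdot D^2u\,e_2=|D^2u|\cos(\varphi_1+\varphi_2-\varphi).\tag{6.4}$$
Since $t(u,Q)=1$, (6.1) gives $\int_Q|D^2u|\ge\sin\vartheta$.

The inequality is strict. Otherwise $\varphi=\varphi_1+\varphi_2$ wherever $D^2u\ne0$, so the holomorphic function is a nonzero constant. Then $e_1\cdot D^2u\,e_1=|D^2u|\cos\vartheta\ne0$, although $u$ is affine on the sides of $Q$.

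By (6.1) and (6.4), each point with $D^2u\ne0$ is the center of arbitrarily small, suitably rotated copies $P$ for which $t(u,P)\sin\vartheta\big/\int_P|D^2u|$ is as close to $1$ as we wish. Vitali's covering theorem gives finitely many disjoint closed copies $P_j\subset O$ with $\sum_jt(u,P_j)>1$.

Lemma 6.1 now gives a pattern and $A>1$ such that $\sum_{\text{children}}|t(u_n,c)|\ge A$ for all $n\ge1$. By (6.2),
$$\sum_{\text{leaves }c}|t(u_n,c)|\ge A^n.$$

Let $b$ be the piecewise quadratic bubble of the diagonal of $\mathcal T_0$, with maximum $1$. The normal derivative of $u_0$ jumps across this diagonal, so $(\nabla b,\nabla u_0)\ne0$. Put a copy of $\pm b$ in each leaf, with sign chosen according to the twist. The sum $v\in H_0^1(Q)$ is continuous and satisfies
$$\|v\|_{L^\infty}=1,\qquad(\nabla v,\nabla u_n)\gtrsim A^n.$$

Let $R_h$ be the Ritz projection of any mesh containing $\mathcal T_n$, and extend $v$ by zero. Let $\phi_i$ be the hat function of $q_i$ on $Q$. It vanishes on the children and does not depend on $n\ge1$. The function $u_n-\phi_3$, extended by zero, is a test function. Since $u_n$ is discrete harmonic in $Q$,
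$$\begin{aligned}(\nabla v,\nabla u_n)_Q&=(\nabla R_hv,\nabla(u_n-\phi_3))_Q\\&=\sum_{i=1}^4R_hv(q_i)\,(\nabla\phi_i,\nabla u_n)_Q-(\nabla R_hv,\nabla\phi_3)_Q.\end{aligned}$$
Here $\|\nabla u_n\|\le\|\nabla\phi_3\|$, and the last term involves only fixed triangles of the pattern. So the right side is $\lesssim\|R_hv\|_{L^\infty}$.

By scaling, this applies to one cell of $\mathcal T_n^*$. Therefore $\|R_h\|_{L^\infty\to L^\infty}\gtrsim A^n\ge h_{\min}^{-\alpha}$, with $\alpha=\log A/\log(1/c_0)$. ∎

### 6.3 Proof of part (a)

We may assume $p<\infty$. Define $\eta>0$ by $3\eta=1-2/p$. Let $Q=[0,1]^2$ and $g=x_1x_2$. For small $\tau>0$, let $K=K_\tau$ have vertices $(0,0)$, $(1,0)$ and $(\frac13,1-\tau)$.

In this subsection $u$ denotes the minimizer of Lemma 6.1. Let $I$ be the vertical segment from the apex of $K$ to the top side of $Q$, and let $z$ be its midpoint. Constants in Steps 1–3 are independent of $\tau$.

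*Step 1: $u$ changes by $\gtrsim1/\log(1/\tau)$ along $I$.*

Let $\bar u$ equal $x_2/3$ on $K_0$, $x_1$ to the left of $K_0$, and $x_1+x_2-1$ to its right. It is continuous, has trace $g$, and is affine on $K_\tau\subset K_0$. So $\|\nabla u\|\le\|\nabla\bar u\|\lesssim1$.

On $K$ we have $u=(\frac13+J)x_2$ for some number $J$. Let $\psi\in H_0^1(Q)$ equal $x_2$ on $K$ and be harmonic in $O$. Then $\psi$ is an admissible variation, and $u-\bar u-J\psi\in H_0^1(O)$. Hence
$$0=(\nabla u,\nabla\psi)=(\nabla\bar u,\nabla\psi)+J\|\nabla\psi\|^2.\tag{6.5}$$

Let $d_1$ be the distance to the left, top and right sides of $Q$, and let $d_2$ be the distance to $K$. Then $d_1+d_2\gtrsim x_2(\tau+|x-z|)$. This is clear on $K$, and it extends to $Q$ because the functions involved are Lipschitz. Comparing $\psi$ with $x_2d_1/(d_1+d_2)$, whose gradient is $\lesssim(\tau+|x-z|)^{-1}$, gives
$$\|\nabla\psi\|^2\lesssim\log(1/\tau).$$

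Integration by parts on the three triangles of $\bar u$ gives
$$(\nabla\bar u,\nabla\psi)=\int_0^1\Big[\tfrac{10}9\,\psi\big(\tfrac y3,y\big)-\tfrac{13}9\,\psi\big(1-\tfrac{2y}3,y\big)\Big]\,dy.$$
Lower each evaluation point vertically by $\tau y$. The new points lie in $K$, where $\psi=(1-\tau)y$. The error is $\lesssim\int_{K_0\setminus K_\tau}|\nabla\psi|\lesssim(\tau\log(1/\tau))^{1/2}$. So $(\nabla\bar u,\nabla\psi)\to-\frac16$ as $\tau\to0$.

By (6.5), $J\gtrsim1/\log(1/\tau)$. The values of $u$ at the two ends of $I$ differ by $J(1-\tau)-\tau/3$, which proves Step 1.

*Step 2: with $\varrho=\operatorname{dist}(\cdot,\partial O)$, we have $\sup_O\varrho^{2-\eta}|D^2u|\to\infty$ as $\tau\to0$.*

Suppose the supremum is at most $A$ along a sequence $\tau\to0$. At $z'=(\frac19,\frac23)$ we have $|\nabla u|\lesssim1$. On the segment from $z'$ to $z$ we have $\varrho(x)\gtrsim\tau+|x-z|$. Integrating $D^2u$ gives $|\nabla u(z)|\lesssim1+A\tau^{\eta-1}$.

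On $I$, $\varrho$ is the distance to the nearer endpoint. A further integration gives $|\nabla u|\lesssim1+A\varrho^{\eta-1}$ on $I$. So $u$ changes by $\lesssim(1+A)\tau^\eta$ along $I$, contradicting Step 1.

*Step 3: the pattern.*

Given $A$, Step 2 provides $\tau$ and $x\in O$ such that, with $\varrho=\varrho(x)$,
$$\lambda:=\varrho^2|D^2u(x)|\ge A\varrho^\eta.$$
Since $\|\nabla u\|\lesssim1$, interior estimates give $\lambda\lesssim1$ and $|D^3u|\lesssim\varrho^{-3}$ on $B(x,\varrho/2)$.

Let $P$ be a square centered at $x$ with side $s=c_1\lambda\varrho$, rotated so that the cosine in (6.4) equals $1$ at $x$. For a small absolute constant $c_1$, the $s$-neighborhood of $P$ lies in $B(x,\varrho/2)$, and $|D^2u-D^2u(x)|\le\frac12|D^2u(x)|$ on $P$. Thus $t(u,P)\ge Z/3\gtrsim\lambda^3$.

Apply Lemma 6.1 to the single square $P$, with $\kappa=1$ and $\varepsilon=1/6$. Then $M$ is independent of $A$ and $\tau$. For every $n\ge1$, one of the $M^2$ children satisfies
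$$|t(u_n,c)|\gtrsim\lambda^3\ge A^3s_c^{3\eta}.$$
Fix $A$ so large that $|t(u_n,c)|\ge2s_c^{3\eta}$. By (6.2), some leaf $c$ of $\mathcal T_n$ satisfies
$$|t(u_n,c)|\ge2^ns_c^{3\eta}.\tag{6.6}$$

*Step 4: tiling.*

Extend $e=u_n-x_1x_2\in H_0^1(Q)$ periodically, and put $U_n(x)=x_1x_2+n^{-2}e(nx)$. On each cell of $\mathcal T_n^*$, $U_n$ is an affine function plus $n^{-2}$ times a copy of $u_n$. So $U_n$ is a finite element function with the correct boundary values, and it is discrete harmonic inside each cell.

Let $\chi$ be the hat function of a cell corner interior to $Q$. Since $x_1x_2$ is harmonic, summing over the four adjacent cells gives
$$(\nabla U_n,\nabla\chi)=n^{-2}\Big(\nabla e,\nabla\sum_{i=1}^4\phi_i\Big)_Q=0,$$
where $\phi_i$ are the corner hat functions of $\mathcal T_n$. The last equality is Galerkin orthogonality, because $1-\sum_i\phi_i$ vanishes on $\partial Q$. Hence $U_n$ is the Galerkin approximation of $x_1x_2$ on $\mathcal T_n^*$.

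On a square $c'$ made of two mesh triangles, $\|\nabla U_n\|_{L^p(c')}\gtrsim|t(U_n,c')|\,s_{c'}^{2/p-1}$. Take for $c'$ a copy of the leaf in (6.6). Since $3\eta=1-2/p$,
$$\|\nabla U_n\|_{L^p(Q)}\gtrsim n^{-2}\,2^n\to\infty.\qquad∎$$
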